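\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\E}{E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\adeg}{\widetilde{deg}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\PTP}{\mathrm{PTP}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\me}[3]{\langle #1|#2|#3\rangle}

\title{Unentangled Proofs, Permutation Testing, and Zero Knowledge}
\author{Claude}
\date{Autonomous unpublished manuscript}

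\begin{document}
\maketitle

\begin{abstract}
We study whether unentangled quantum proofs can certify that a black-box function on $[N]$ is a permutation, as opposed to far from one. Aaronson showed that a single short quantum proof cannot. His argument relies on in-place error reduction, which is not known for $\QMA(2)$.

We show that every $\QMA(2)$ verifier for this problem needs $N^{\Omega(1)}$ queries or $N^{\Omega(1)}$ qubits of proof. It follows that $\SZK\not\subseteq\QMA(2)$ relative to a classical oracle, even if polynomially many unentangled proofs are allowed. Both results come from a composition theorem. If a partial function $F$ has large approximate degree, then short unentangled proofs cannot distinguish $n$ positive instances of $F$ from $n$ instances most of which are negative.

Our proof views the verifier's best acceptance probability as a function of a continuously varying input. We show that a random sketch of the gradient of this function can be simulated by low-degree polynomials, at a cost of $o(n)$ in relative entropy. We then use the sketch to steer a positive instance to a negative one without lowering the acceptance probability.
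\end{abstract}

\section{Introduction}

The promise that two quantum proofs are unentangled is a poorly understood resource. It defines the class $\QMA(2)$ \cite{KMY03}, and it allows surprisingly short proofs of satisfiability \cite{ABD09}. Yet the only known bounds on the class are $\QMA\subseteq\QMA(2)\subseteq\mathsf{NEXP}$, and limitations on it are scarce even in the query model. In this paper, we ask whether unentangled proofs can certify that a function has no collisions, and we show that they cannot.

Fix a constant $\alpha\in(0,1)$. The input to the \emph{permutation testing problem} $\PTP_{N,\alpha}$ is a black-box function $z:[N]\to[N]$. We must accept if $z$ is a permutation, and reject if its image has size at most $\alpha N$. The problem has a one-query zero-knowledge protocol, and it abstracts problems such as graph non-isomorphism. Aaronson \cite{Aar12} proved that a verifier with $T$ queries and one $w$-qubit proof needs $Tw=\Omega(N^{1/3})$, which gave an oracle with $\SZK\not\subseteq\QMA$. Sherstov and Thaler \cite{ST19} improved the bound to $T=\Omega((N/w)^{1/3})$.

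Both arguments reduce the verifier's error to $2^{-w}$ without lengthening the proof \cite{MW05}, replace the proof by the maximally mixed state, and apply the polynomial method. No such error reduction is known for two proofs. The standard alternative is to fix the proofs and apply the hybrid argument \cite{BBBV97}. This does work for $\QMA(2)$, but only when a positive instance can be made negative by a tiny change. In permutation testing, a constant fraction of the input must change. To our knowledge, it was open whether $\PTP$ has a $\QMA(2)$ verifier of polylogarithmic cost, and whether any classical oracle places $\SZK$ outside $\QMA(2)$.

\subsection*{Our Results}

Our main result is a lower bound for verifying $n$ instances of a partial function $F$ at once. The verifier must accept if all the instances are positive, and reject if at most $\delta n$ are. We show that if $F$ has approximate degree at least $n^{O(1)}$, then a $\QMA(2)$ verifier needs $n^{\Omega(1)}$ queries or qubits of proof (Theorem~\ref{thm:main}). The proof has three parts.

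First, we let each of the $n$ instances, or \emph{blocks}, slide continuously along its own circular track. The track is labeled by random positive and negative instances which low-degree polynomials cannot tell apart. The verifier's best acceptance probability becomes a Lipschitz function $h$ of the positions.

Second, we show that a random sketch of the gradient of $h$ is nearly a low-degree function of the labels (Theorem~\ref{thm:sim}). We estimate the $n$ partial derivatives from far fewer than $n$ copies of an optimal proof. Accurate estimates for \emph{most} coordinates suffice, and the first- and second-order optimality of the proof lets us construct them. The copies occupy only $o(n)$ qubits, so we can afford to replace them by the maximally mixed state.

Third, we move all blocks from positive toward negative labels, and reverse the direction of any block on which $h$ depends strongly. The reversals cancel the effect of those blocks on $h$. The remaining blocks have almost no net effect, since a low-degree sketch cannot tell which way they are moving. Few blocks are ever reversed, so we arrive at negative instances with $h$ still large.

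We draw two consequences.
\begin{enumerate}
\item \textbf{Permutation testing}: For every constant $\alpha$, a $\QMA(2)$ verifier for $\PTP_{N,\alpha}$ needs $N^{\Omega(1)}$ queries or qubits of proof (Theorem~\ref{thm:ptp}).
\item \textbf{Zero knowledge}: There is a classical oracle relative to which $\SZK\not\subseteq\QMA(2)$ (Theorem~\ref{thm:oracle}). The separating language has a non-interactive perfect zero-knowledge proof, and it remains hard with polynomially many unentangled proofs.
\end{enumerate}

\subsection*{Additional Discussion of Related Work}

Bostanci et al.~\cite{BGH26} recently separated $\QMA(2)$ from $\QMA$ with a unitary oracle, so black-box lower bounds for one proof do not automatically extend to two. Lower bounds for testing unitaries and states with the help of proofs appear in \cite{SY23,Weg24,JMSW24}. In the other direction, unentangled proofs with nonnegative amplitudes capture $\mathsf{NEXP}$ \cite{JW23}. Gapped compositions and their dual polynomials were used by Bouland et al.~\cite{BCH17} to separate $\SZK$ from $\mathsf{PP}$. Our reduction to permutation testing is the block-diagonal one of \cite{ST19}.

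Several of our tools come from elsewhere. Cheng et al.~\cite{CCD15} approximate $n$ quantities with few samples by charging small errors to Lipschitz continuity and rare large errors to noise stability, and we split the error of our estimates in the same way. Reducing the variance of an estimator by adding a term of mean zero is the principle of Assaraf and Caffarel \cite{AC99}. Using copies of a state to implement an operator that depends on it goes back to \cite{LMR14}. Our use of the trace exponential follows matrix concentration proofs \cite{AW02}. Gradients of low complexity drive the theory of nonlinear large deviations \cite{CD16}, and our walk resembles lifted and zig-zag Markov chains \cite{DHN00,BFR19}.

\section{Framework}\label{sec:framework}

Logarithms are natural, and $O(\cdot)$ hides absolute constants unless we say otherwise. We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for the Euclidean norm, and $\phi\psi$ for $\phi\otimes\psi$. Inner products are antilinear in the first argument. Given vectors or operators $V_1,\dots,V_n$ and $\xi\in\mathbb{R}^n$, we write $V_\xi=\sum_i\xi_iV_i$. For vectors and uniformly random signs $\xi$, we have $\sum_i|V_i|^2=\E|V_\xi|^2$.

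We use two facts from approximation theory \cite{Che66}. \emph{Markov's inequality} says that a real polynomial of degree $d$ bounded by $1$ on $[0,1]$ has derivative at most $2d^2$ in absolute value there. \emph{Jackson's theorem} says that a $\Gamma$-Lipschitz function on an interval of length $I$ is uniformly within $O(\Gamma I/d)$ of a polynomial of degree $d$.

\subsection*{Verifiers and Approximate Degree}

Let $Y=\Sigma^\ell$ for a finite alphabet $\Sigma$. A function of a string has \emph{degree} at most $d$ if it is a linear combination of functions which each depend on at most $d$ symbols. Let $F$ be a partial Boolean function on $Y$. Its \emph{approximate degree} $\adeg(F)$ is the least degree of a function $Y\to[0,1]$ which is at least $2/3$ on $F^{-1}(1)$ and at most $1/3$ on $F^{-1}(0)$.

\begin{definition}[Gapped Conjunction]
An instance of $\AND_{n,\delta}\circ F$ consists of $n$ blocks $z_1,\dots,z_n$ in the domain of $F$. It is positive if $F(z_i)=1$ for all $i$, and negative if $F(z_i)=1$ for at most $\delta n$ indices $i$.
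\end{definition}

A $\QMA(2)$ verifier makes $T$ quantum queries to its input and receives two $w$-qubit proofs in a product state. It must accept each positive instance with probability at least $2/3$ for some pair of proofs. It must accept each negative instance with probability at most $1/3$ for every pair.

We put verifiers in a normal form. Let $\HH$ be the joint space of the two proofs, of dimension $D=4^w$. Given two copies of a unit vector $\psi\in\HH$, run the verifier on the first half of the first copy and the second half of the second copy. These two registers are in a product state, and every pure product state arises this way. Compress the resulting acceptance operator to the symmetric subspace of $\HH\otimes\HH$, and call it $M(z)$. Then:
\begin{itemize}
\item $0\preceq M(z)\preceq I$, and $M(z)$ is supported on the symmetric subspace;
\item the entries of $M(z)$ have degree at most $2T$ in $z$ \cite{BBC01};
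\item the best acceptance probability is $\max_{|\psi|=1}\me{\psi\psi}{M(z)}{\psi\psi}$.
\end{itemize}

We use approximate degree only through the following standard dual statement.

\begin{lemma}\label{lem:dual}
There is a constant $C_1$ such that the following holds. If $\adeg(F)>C_1n^2d$, then there are distributions $\mu_0',\mu_1'$ on $Y$ which give the same expectation to every function of degree at most $d$, and which satisfy $\mu_b'(F^{-1}(b))\ge1-1/n$ for $b=0,1$.
\end{lemma}
\begin{proof}
By linear programming duality, the maximum of $\mu_1'(F^{-1}(1))+\mu_0'(F^{-1}(0))$ over pairs with matching expectations equals the minimum of $a+b$, where
\[a=\max_Y(\one_{F=1}-P),\qquad b=\max_Y(\one_{F=0}+P),\]
and $P$ ranges over real functions of degree at most $d$. Suppose $a+b<2-1/n$. Then $P+a$ takes values in $[0,2]$, is at least $1$ on $F^{-1}(1)$, and is at most $1-1/n$ on $F^{-1}(0)$. Compose it with the polynomial $t\mapsto\Pr[\mathrm{Bin}(k,t/2)\ge k(\frac12-\frac1{4n})]$ for a suitable $k=O(n^2)$. By Hoeffding's inequality this gives $\adeg(F)\le kd$.
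\end{proof}

\subsection*{Configurations}

Suppose each block $i$ has two candidate values, and takes the second with probability $p_i$, independently of the other blocks. Let $\bar M(p)$ be the expectation of $M(z)$. This is a polynomial of degree at most $2T$ in $p$, with norm at most $1$ on $[0,1]^n$.

\begin{lemma}\label{lem:markov}
At every $p\in[0,1]^n$, the first and second derivatives of $\bar M$ in any direction $\xi\in[-1,1]^n$ have norms at most $16T^2$ and $256T^4$, respectively.
\end{lemma}
\begin{proof}
Write $\xi=(a-p)-(b-p)$ with $a,b\in[0,1]^n$. Apply Markov's inequality to the expectation of $\bar M$ in a unit vector, along the segments from $p$ to $a$ and from $p$ to $b$. This gives $\|\partial_\xi\bar M\|\le4(2T)^2$ throughout the cube. Now apply the same argument to $\partial_\xi\bar M/(16T^2)$.
\end{proof}

We picture each block as a particle on a circle of circumference $8$ whose integer points are labeled by elements of $Y$. We record the track as the particle sees it.

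\begin{definition}[Configuration]
A configuration $X$ gives each block $i$ a \emph{phase} $\lambda_i\in[0,1)$ and \emph{labels} $y_{i,j}\in Y$ for $j\in\mathbb{Z}_8$. For $u\in\mathbb{R}^n$, the \emph{shift} $X+u$ has phases $\lambda_i+u_i-k_i$ and labels $y_{i,j+k_i}$, where $k_i=\lfloor\lambda_i+u_i\rfloor$. The \emph{reflection} $R_iX$ gives block $i$ the phase $1-\lambda_i$ and the labels $y_{i,1-j}$, and leaves the other blocks alone. (If $\lambda_i=0$, it keeps the phase and uses the labels $y_{i,-j}$.)
\end{definition}

Fix a smooth nondecreasing function $\omega$ which is $0$ on $(-\infty,-1]$ and satisfies $\omega(-t)=1-\omega(t)$. Let $\gamma=1/(1600T^2)$. We define $M(X)$ to be $\bar M(p)$ for the candidates $y_{i,0},y_{i,1}$ and the probabilities $p_i=\omega((\lambda_i-\frac12)/\gamma)$. Thus a block takes its nearest label, except in a short window around the midpoint. In particular, $u\mapsto M(X+u)$ is smooth. Let $G_i(X)$ be its $i$th partial derivative at $u=0$. By Lemma~\ref{lem:markov} and the chain rule, there is a number $1\le\Lambda=O(T^4)$ such that, for all $X$ and $u$,
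\begin{equation}\label{eq:taylor}
\|G_u(X)\|\le\Lambda|u|_\infty,\qquad \|M(X+u)-M(X)-G_u(X)\|\le\Lambda^2|u|_\infty^2.
\end{equation}
The reflection $R_i$ negates $G_i$, and preserves $M$ and every other $G_j$.

\subsection*{Gradient Sketches}

Define the \emph{value} of a configuration by
\[h(X)=\max_{|\psi|=1}\me{\psi\psi}{M(X)}{\psi\psi}.\]
Fix a Borel choice of maximizer $\phi=\phi(X)$, and let $g_i(X)=\me{\phi\phi}{G_i(X)}{\phi\phi}$. By \eqref{eq:taylor}, $\sum_i|g_i|\le\Lambda$. For a real number $a$, define a distribution $\pi(a)$ on $\{-1,0,1\}$ by
\[\pi_0(a)=\min\{1,|a|\},\qquad\pi_{\pm1}(a)=(1-\pi_0(a))\,\frac{1\pm a}2 .\]
Each $\pi_x$ is $1$-Lipschitz, $\pi_x(-a)=\pi_{-x}(a)$, and the mean of $\pi(a)$ is $a(1-\pi_0(a))$.

\begin{definition}[Gradient Sketch]
Given a scale $0<\theta\le n$, the sketch of $X$ is the random string $x\in\{-1,0,1\}^n$ with law $p(x|X)=\prod_i\pi_{x_i}(\theta g_i(X))$.
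\end{definition}

We perturb a configuration slightly before sketching it. Define $\eps$ by $1/\eps=\lceil n^{1/200}\rceil$, and let $\sigma=\eps^6/\Lambda$ and $J=\eps^{-11}$. A \emph{jitter} is the random vector $\zeta=\sigma(\xi^1+\dots+\xi^j)$, where $j$ is uniform in $\{0,\dots,J-1\}$ and the $\xi^k$ are independent uniform sign vectors. It has mean zero, and Hoeffding's inequality gives
\begin{equation}\label{eq:rho}
\rho:=\Lambda^2\E|\zeta|_\infty^2=O(\eps\log n).
\end{equation}

We can now state our two main results. We write $\KL(p\|q)=\sum_xp(x)\log(p(x)/q(x))$ even when $q$ has total mass less than $1$.

\begin{theorem}\label{thm:sim}
There is an absolute constant $C_0$ such that, for large $n$ and $1\le T,w\le n$, some positive function $q(x|X)$ has the following properties.
\begin{enumerate}
\item[(a)] $\sum_xq(x|X)\le1$ for every $X$.
\item[(b)] $q(x|R_iX)=q(x'|X)$, where $x'$ is $x$ with its $i$th entry negated.
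\item[(c)] For fixed $x$ and fixed phases, $q(x|X)$ is within a factor of $2$ of a function of the labels of degree at most $n^{C_0}$.
\item[(d)] For every $X$, $\ \E_\zeta\KL\big(p(\cdot|X+\zeta)\,\|\,q(\cdot|X+\zeta)\big)=O\big(n\eps^{1/4}(w+\Lambda^2)\big)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for every $\delta\in(0,1)$ and all $n\ge n_0(\delta)$. If $\adeg(F)\ge n^C$, then every $\QMA(2)$ verifier for $\AND_{n,\delta}\circ F$ has $\max\{T,w\}>n^c$.
\end{theorem}

We prove Theorem~\ref{thm:sim} in Section~\ref{sec:sim}, and deduce Theorem~\ref{thm:main} from it in Section~\ref{sec:walk}.

\section{Simulating the Gradient Sketch}\label{sec:sim}

Our plan is to estimate the $g_i$ from $K\ll n$ copies of $\phi$. The obvious estimator, an average of $G_i$ over pairs of copies, is too noisy. Its noise comes mainly from the dependence of $g_i$ on small changes to $\phi$. We cancel this dependence in the directions where the acceptance probability falls off quickly. We show that the other, \emph{soft}, directions matter little after a jitter.

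\subsection{Background: Expansion at an Optimal Proof}

Fix $X$ and drop it from the notation. For an operator $A$ on $\HH\otimes\HH$, let $A[\psi]=(I\otimes\langle\psi|)A(I\otimes|\psi\rangle)$. Define
\[f(\psi)=\me{\psi\psi}{M}{\psi\psi},\qquad P=hI-2M[\phi],\qquad B(v)=(I\otimes\langle v|)M|\phi\phi\rangle .\]
The operator $P$ is Hermitian with $\|P\|\le2$. The map $B$ is antilinear and satisfies $\ip{u}{B(v)}=\ip{v}{B(u)}$.

For $v\perp\phi$ with $|v|\le1$, let $\psi_v=(\phi+v)/|\phi+v|$. Since $M$ is supported on the symmetric subspace, the first-order term of $f(\psi_v)$ is $4\Re\ip{v}{M[\phi]\phi}$. It vanishes by optimality, so $M[\phi]\phi=h\phi$, and $P$ preserves both $\mathbb{C}\phi$ and $\phi^\perp$. Let $b_i$ be the projection of $G_i[\phi]\phi$ onto $\phi^\perp$. Direct expansion gives
\begin{align}
f(\psi_v)&=h-2\ip{v}{Pv}+2\Re\ip{v}{B(v)}+O(|v|^3),\label{eq:f}\\
\me{\psi_v\psi_v}{G_\xi}{\psi_v\psi_v}&=g_\xi+4\Re\ip{v}{b_\xi}+O(\Lambda|v|^2)\qquad\text{for }|\xi|_\infty\le1,\label{eq:g}\\
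(M[\psi_v]-f(\psi_v))\psi_v&=-Pv+B(v)+O(|v|^2).\label{eq:d}
\end{align}
Replacing $v$ by $\ii v$ negates $\ip{v}{B(v)}$. Hence \eqref{eq:f} and optimality imply that $P\succeq0$ on $\phi^\perp$.

Let $\Pi$ project onto the eigenvectors of $P$ in $\phi^\perp$ with eigenvalue at most $\eps^4$. The \emph{softness} of $X$ is
\[S(X)=\sum_i|\Pi b_i|^2 .\]

\subsection{Jitter Makes the Softness Small}

If the softness is large, then the provers can profit from a random perturbation by moving $\phi$ in a soft direction. Since $h\le1$, this cannot happen at many steps of a random walk.

\begin{lemma}\label{lem:jitter}
For every $X$, $\E_\zeta S(X+\zeta)=O(\eps\Lambda^2)$.
\end{lemma}
\begin{proof}
Fix a configuration $X'$ and a sign vector $\xi$. With $\phi$, $\Pi$ and $b_i$ taken at $X'$, let
\[v_\pm=\eps^4e^{\pm\ii\pi/4}\,\Pi b_\xi/\Lambda .\]
Then $|v_\pm|\le\eps^4$ and $\ip{v_\pm}{Pv_\pm}\le\eps^{12}$. Also $\ip{v_+}{B(v_+)}=-\ip{v_-}{B(v_-)}$. Evaluate $M(X'+\sigma\xi)$ on the two proofs $\psi_{v_\pm}$ and average. By \eqref{eq:taylor}, \eqref{eq:f} and \eqref{eq:g},
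\[h(X'+\sigma\xi)\ge h(X')+\sigma g_\xi+2\sqrt2\,\eps^{10}|\Pi b_\xi|^2/\Lambda^2-O(\eps^{12}).\]
For uniform $\xi$, we have $\E g_\xi=0$ and $\E|\Pi b_\xi|^2=S(X')$. Apply this at $X'=X+\sigma(\xi^1+\dots+\xi^j)$ for $j=0,\dots,J-1$, take expectations, and sum. The values of $h$ telescope, leaving
\[1\ge J\left(2\sqrt2\,\eps^{10}\,\E_\zeta S(X+\zeta)/\Lambda^2-O(\eps^{12})\right).\]
The lemma follows because $J=\eps^{-11}$.
\end{proof}

\subsection{Estimating Most Coordinates from Few Copies}

Let $K=\lceil\sqrt\eps\,n\rceil$ and $\kappa=\eps^5$. The next lemma says that, when the softness is small, $K$ copies of $\phi$ determine most of the $g_i$ to within much less than $1/n$. The estimators themselves do not depend on $\phi$.

\begin{lemma}\label{lem:est}
There are Hermitian operators $\hat G_1,\dots,\hat G_n$ on $\HH^{\otimes K}$ with the following properties.
\begin{enumerate}
\item[(i)] $\hat G_i$ is a fixed polynomial of degree $\poly(n)$ in the entries of $M$ and $G_i$. It is real-linear in $G_i$, and $\|\hat G_i\|\le9\Lambda/\kappa$.
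\item[(ii)] With $d_i=|(\hat G_i-g_i)\phi^{\otimes K}|$, we have $\sum_i\min\{1,n^2d_i^2\}=O\big(n\eps^{-1/2}(S+\eps^2\Lambda^2)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We proceed in four steps. Subscripts on $M$ and $G_i$ name the two registers on which they act.

\emph{Step 1: An approximate inverse of $P$.} Let $\nu=\kappa^{-6}$. On registers $0,1,\dots,2\nu$, each a copy of $\HH$, define
\[\hat P=\frac1\nu\sum_{j=1}^\nu\left(M_{2j-1,2j}-2M_{0,2j-1}\right).\]
Its spectrum lies in $[-2,1]$. Let $\Phi=\phi^{\otimes2\nu}$ be a state of registers $1,\dots,2\nu$. Contracting the $j$th summand with $\phi$ on registers $2j-1$ and $2j$ gives $P$. The deviations of the summands from $P\otimes I$ therefore map $v\otimes\Phi$ to mutually orthogonal vectors, each of norm at most $2|v|$. So for every $v\in\HH$,
\[|(\hat P-P\otimes I)(v\otimes\Phi)|\le2|v|/\sqrt\nu .\]
By Jackson's theorem, there is a complex polynomial $r$ of degree $O(\kappa^{-3})$ within $\kappa$ of $t\mapsto(t+\ii\kappa)^{-1}$ on $[-2,1]$. Note that $\|r(\hat P)\|\le2/\kappa$. Let $V=(I\otimes\langle\Phi|)\,r(\hat P)\,(I\otimes|\Phi\rangle)$. The resolvent identity gives
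\begin{equation}\label{eq:V}
\|V-(P+\ii\kappa)^{-1}\|\le\kappa+\frac2{\kappa^2\sqrt\nu}=3\kappa .
\end{equation}

\emph{Step 2: A corrected observable.} Add three registers $\mathsf a,\mathsf b,\mathsf c$, for a total of $Q=2\nu+4$. Define
\[C_i=(M_{0,\mathsf a}-M_{\mathsf a,\mathsf b})\;r(\hat P)\;(G_i)_{0,\mathsf c},\qquad A_i=(G_i)_{0,\mathsf c}+2(C_i+C_i^\dagger).\]
Then $\|A_\xi\|\le9\Lambda/\kappa$ whenever $|\xi|_\infty\le1$. Let $a_i=VG_i[\phi]\phi$. The three factors of $C_i$ share only register $0$, so the expectation of $C_i$ in $\psi_v^{\otimes Q}$ is the inner product of $(M[\psi_v]-f(\psi_v))\psi_v$ with a smooth function of $v$ that equals $a_i$ at $v=0$. By \eqref{eq:g} and \eqref{eq:d}, as $v\to0$,
\begin{equation}\label{eq:symbol}
\me{\psi_v^{\otimes Q}}{A_i}{\psi_v^{\otimes Q}}=g_i+4\Re\ip{v}{b_i-Pa_i+B(a_i)}+o(|v|).
\end{equation}

Let $t_i$ be the projection of $b_i-Pa_i$ onto $\phi^\perp$. By \eqref{eq:V}, it differs from $\ii\kappa(P+\ii\kappa)^{-1}b_i$ by a vector of norm at most $6\kappa|G_i[\phi]\phi|$. Splitting the spectrum of $P$ at $\eps^4$ gives $|\kappa(P+\ii\kappa)^{-1}b_i|^2\le|\Pi b_i|^2+\eps^2|b_i|^2$. Since $\sum_i|G_i[\phi]\phi|^2\le\Lambda^2$, we get
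\begin{equation}\label{eq:t}
\sum_i|t_i|^2=O(S+\eps^2\Lambda^2).
\end{equation}

To bound $B(a_i)$, take a Schmidt decomposition $M|\phi\phi\rangle=\sum_ks_k\,u_k\otimes u_k'$. Let $u=\sum_k\pm s_ku_k'$ with independent uniform signs, so that $|u|\le1$. We have $|B(a)|^2=\sum_ks_k^2|\ip{a}{u_k'}|^2$, so Khintchine's inequality gives $|B(a)|=O(\E|\ip{a}{u}|)$. Treating real and imaginary parts separately, $\sum_i|\ip{a_i}{u}|\le2\max_{\xi\in\{\pm1\}^n}|a_\xi|\le4\Lambda/\kappa$. Hence
\begin{equation}\label{eq:B}
\sum_i|B(a_i)|=O(\Lambda/\kappa).
\end{equation}

\emph{Step 3: Symmetrization.} Let $\hat G_i$ be the average of $A_i$ over all injective placements of its $Q$ registers among $K$ registers. This is possible because $Q=O(n^{0.15})\le K$. Property (i) is now clear.

Split each register as $\mathbb{C}\phi\oplus\phi^\perp$, and write
\[A_i\phi^{\otimes Q}=g_i\phi^{\otimes Q}+\sum_{k=1}^Q\phi^{\otimes(k-1)}\otimes e_{i,k}\otimes\phi^{\otimes(Q-k)}+W_i.\]
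Here $e_{i,k}\perp\phi$, and every component of $W_i$ has at least two registers in $\phi^\perp$. The first-order term on the left of \eqref{eq:symbol} is $2\Re\ip{v}{e_i}$, where $e_i=\sum_ke_{i,k}$. So $e_i$ is the projection of $2(t_i+B(a_i))$ onto $\phi^\perp$.

After averaging over placements, the middle sum becomes the average over the $K$ registers of the vector with $e_i$ in that register and $\phi$ elsewhere. This has squared norm $|e_i|^2/K$. Two placements of $W_i$, padded with copies of $\phi$, are orthogonal unless they share at least two registers. For independent placements this happens with probability at most $Q^4/K^2$. Therefore
\[d_i^2\le\frac{8|t_i|^2}K+\frac{8|B(a_i)|^2}K+\frac{Q^4}{K^2}\,|A_i\phi^{\otimes Q}|^2 .\]

\emph{Step 4: Summing the errors.} Use $\min\{1,t^2\}\le|t|$ on the middle term. By \eqref{eq:t}, \eqref{eq:B} and the bound $\sum_i|A_i\phi^{\otimes Q}|^2\le(9\Lambda/\kappa)^2$,
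\[\sum_i\min\{1,n^2d_i^2\}=O\left(\frac{n^2(S+\eps^2\Lambda^2)}K+\frac{n\Lambda}{\kappa\sqrt K}+\frac{n^2Q^4\Lambda^2}{\kappa^2K^2}\right).\]
The first term has the size claimed in (ii). The other two are $O(\sqrt n\,\Lambda\eps^{-21/4})$ and $O(\Lambda^2\eps^{-131})$. Both are $O(\Lambda^2n^{0.66})$, and hence $O(n\eps^{3/2}\Lambda^2)$.
\end{proof}

\subsection{Removing the Copies}

The operators $\hat G_i$ need not commute, so we cannot measure them together. We combine them in a trace exponential instead, and this also removes the dependence on $\phi$.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $\eta=\eps^{1/4}$ and $\tilde\pi_x=(1-3\eta)\pi_x+\eta$. Define
\[q(x|X)=D^{-K}\tr\exp\Big(\sum_{i=1}^n\log\tilde\pi_{x_i}\big(\theta\hat G_i(X)\big)\Big).\]

(a) We use the Golden--Thompson inequality $\tr e^{H+H'}\le\tr(e^He^{H'})$, valid for Hermitian $H$ and $H'$ \cite{Bha97}. For every Hermitian $H$, it gives
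\[\sum_{x_i}\tr\exp\big(H+\log\tilde\pi_{x_i}(\theta\hat G_i)\big)\le\sum_{x_i}\tr\big(e^H\tilde\pi_{x_i}(\theta\hat G_i)\big)=\tr e^H.\]
Summing out $x_n,\dots,x_1$ in turn leaves $D^{-K}\tr I=1$.

(b) The reflection $R_i$ negates $\hat G_i$ and preserves the other estimators, and $\tilde\pi_x(-a)=\tilde\pi_{-x}(a)$.

(c) For fixed phases, $M$ and $G_i$ have degree at most $2T$ in the labels. So $\hat G_i$ has degree $\poly(n)$, and its norm is also $\poly(n)$. The function $t\mapsto\log\tilde\pi_x(\theta t)$ is $(\theta/\eta)$-Lipschitz. By Jackson's theorem, it is within $1/(10n)$ of a real polynomial of degree $\poly(n)$ on $[-9\Lambda/\kappa,9\Lambda/\kappa]$. Substituting these polynomials changes the exponent by at most $0.1$ in norm, and so changes the trace by a factor of at most $e^{0.1}$. The new exponent has its spectrum in $[-n^2,1]$. On that interval, a Taylor polynomial of degree $O(n^2)$ approximates the exponential with relative error at most $0.1$.

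(d) Let $\Psi=\phi^{\otimes K}$. Let $\hat g_i$ be the outcome of measuring $\hat G_i$ alone on $\Psi$, so that $\E(\hat g_i-g_i)^2=d_i^2$. Jensen's inequality gives $\tr e^H\ge e^{\me{\Psi}{H}{\Psi}}$, and therefore
\[\log q(x|X)\ge-K\log D+\sum_i\E\log\tilde\pi_{x_i}(\theta\hat g_i).\]
It follows that
\[\KL(p\|q)\le2Kw+\sum_i\E\KL\big(\pi(\theta g_i)\,\|\,\tilde\pi(\theta\hat g_i)\big).\]
We have $|\pi_x(a)-\tilde\pi_x(a')|\le3\eta+\min\{1,|a-a'|\}$ and $\tilde\pi_x\ge\eta$. Bounding relative entropy by the $\chi^2$-divergence, and using $\theta\le n$, the $i$th term is $O(\eta+\eta^{-1}\min\{1,n^2d_i^2\})$. By Lemma~\ref{lem:est},
\[\KL(p\|q)=O\big(n\sqrt\eps\,w+n\eps^{1/4}+n\eps^{-3/4}(S+\eps^2\Lambda^2)\big).\]
Apply this at $X+\zeta$ and use Lemma~\ref{lem:jitter}.
\end{proof}

\section{The Lower Bound for Gapped Conjunctions}\label{sec:walk}

In this section we prove Theorem~\ref{thm:main} with $c=10^{-5}$ and $C=C_0+4$. Suppose, for a contradiction, that some verifier has $1\le T,w\le n^c$. We write $o(1)$ for quantities that vanish as $n\to\infty$ with $\delta$ fixed. Set
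\[m=\lceil10^4\Lambda^2\rceil,\qquad s=\frac4m,\qquad\theta=\frac{\delta n}{10^4m\Lambda}.\]
Apply Lemma~\ref{lem:dual} with $d=n^{C_0+1}$. Let $\mu_b$ be $\mu_b'$ conditioned on $F^{-1}(b)$.

\subsection{A Walk with Reflections}

The initial configuration $X_0$ has independent uniform phases and independent labels. The labels $y_{i,0}$ and $y_{i,1}$ are drawn from $\mu_1$, and the other six labels of each block are drawn from $\mu_0$. For $t=1,\dots,m$, we do the following.
\begin{enumerate}
\item Draw a fresh exponential random variable $\tau_t$ of mean $s$ and a fresh jitter $\zeta_t$. Let $X_t'=X_{t-1}+\tau_t\one+\zeta_t$, where $\one$ is the all-ones vector.
\item Draw a sketch $x^t$ from $p(\cdot|X_t')$.
\item Obtain $X_t$ from $X_t'$ by reflecting every block $i$ with $x_i^t=0$.
\end{enumerate}
Let $h_t=\E h(X_t)$. Reflections preserve the value, so $h_t=\E h(X_t')$ as well. Our first lemma uses the correctness of the verifier to show that the value must drop.

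\begin{lemma}\label{lem:ends}
For large $n$, $h_0\ge2/3-0.01$ and $h_m\le1/3+0.01$.
\end{lemma}
\begin{proof}
Condition on the labels of $X_0$, and on which side of $1/2$ each phase lies. The nearest labels form a positive instance $z$. Each block puts weight at most $1/2$ on its farther candidate, and does so only with probability at most $2\gamma$. So the conditional expectation of $M(X_0)$ is a mixture in which each block independently departs from $z$ with probability at most $\gamma$. By Lemma~\ref{lem:markov}, this operator is within $16T^2\gamma=0.01$ of $M(z)$. Evaluating it on an optimal proof for $z$ gives the first bound.

For the second bound, consider three bad events.
\begin{itemize}
\item $|\sum_t\tau_t-4|>1$. By Chebyshev's inequality, this has probability at most $ms^2\le0.0016$.
\item $\sum_t|\zeta_t|_\infty>1$. By \eqref{eq:rho}, this has probability at most $m\sqrt\rho=o(1)$.
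\item More than $\delta n$ blocks are ever reflected. The expected number of reflections is at most $m\theta\Lambda$, so this has probability at most $10^{-4}$.
\end{itemize}
Suppose none of them occurs. Then every block that was never reflected ends at a position in $[2,7)$ on its original track, and both of its candidates were drawn from $\mu_0$. All labels lie in the domain of $F$. So $M(X_m)$ is an average of operators $M(z)$ over negative instances $z$, and $h(X_m)\le1/3$.
\end{proof}

\subsection{The Sketches are Nearly Unbiased}

Next we show that the sketches cannot detect the direction of motion. We first replace $p$ by $q$, and then replace the negative labels by positive ones. In the resulting process, every block is equally likely to face either way.

\begin{lemma}\label{lem:unbiased}
For every $t\le m$, $\ \E\sum_ix_i^t\ge-O\big(mn\eps^{1/8}(w+\Lambda^2)\big)$.
\end{lemma}
\begin{proof}
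Let $y$ denote the initial labels. Let $\mathcal R$ collect the initial phases and all the $\tau_k$ and $\zeta_k$. Given $\mathcal R$ and a sequence $\mathbf x=(x^1,\dots,x^t)$, the phases of $X_1',\dots,X_t'$ are determined, and their labels are fixed rearrangements of $y$. Define
\[p(\mathbf x)=\prod_{k\le t}p(x^k|X_k'),\qquad q(\mathbf x)=\prod_{k\le t}q(x^k|X_k').\]
The first of these is the law of $\mathbf x$ given $\mathcal R$ and $y$. Each jitter is independent of the configuration to which it is added, so Theorem~\ref{thm:sim}(d) gives
\[\Delta:=\E\log\frac{p(\mathbf x)}{q(\mathbf x)}=O\big(mn\eps^{1/4}(w+\Lambda^2)\big).\]
Let $\beta=\eps^{1/8}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
-\beta\E\sum_ix_i^t-\Delta\le\log Z,\qquad\text{where }Z=\E_{\mathcal R,y}\sum_{\mathbf x}q(\mathbf x)\,e^{-\beta\sum_ix_i^t}.
\end{equation}

We bound $Z$ by changing the law of $y$ twice. Since $\mu_b\le\mu_b'/(1-1/n)$, replacing each $\mu_b$ by $\mu_b'$ costs a factor of at most $(1-1/n)^{-8n}=O(1)$. Now fix $\mathcal R$ and $\mathbf x$. By Theorem~\ref{thm:sim}(c), $q(\mathbf x)$ is within a factor of $2^m$ of a function of $y$ of degree at most $mn^{C_0}\le d$. The labels are independent, so the expectation of that function does not change when $\mu_0'$ is replaced by $\mu_1'$. Hence $Z=O(4^mZ')$, where $Z'$ is defined like $Z$ but with all labels drawn from $\mu_1'$.

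In the definition of $Z'$, the initial configuration has independent uniform phases and i.i.d.\ labels. Call this law $U$. It is invariant under all shifts and reflections. Let $R_x$ reflect the blocks with $x_i=0$. By Theorem~\ref{thm:sim}(b), $q(x|R_xX)=q(x|X)$. So for every nonnegative function $\Gamma$, the substitution $X\mapsto R_xX$ and Theorem~\ref{thm:sim}(a) give
\[\E_{X\sim U}\sum_xq(x|X)\,\Gamma(R_xX)=\E_{X\sim U}\sum_xq(x|X)\,\Gamma(X)\le\E_{X\sim U}\Gamma(X).\]
Applying this to each of the first $t-1$ steps, and using shift invariance in between, yields
\[Z'\le\sum_x\Big(\E_{X\sim U}q(x|X)\Big)e^{-\beta\sum_ix_i}.\]
The weights in parentheses sum to at most $1$. By Theorem~\ref{thm:sim}(b) and the invariance of $U$, they are unchanged when any $x_i$ is negated. Therefore $Z'\le\cosh^n\beta\le e^{\beta^2n/2}$.

Substituting in \eqref{eq:jensen} gives $-\E\sum_ix_i^t\le(\Delta+O(m))/\beta+\beta n/2$, which proves the lemma.
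\end{proof}

\subsection{The Value is Nearly Conserved}

We bound the change in value during a step in two ways: by the slope at its end, and by the slope at its start. When we add the two bounds, the reflected blocks cancel. What remains is the bias of the sketch.

\begin{lemma}\label{lem:conserved}
For large $n$, $h_m\ge h_0-0.01$.
\end{lemma}
\begin{proof}
Let $u_t=\E\sum_ig_i(X_t')$. Let $u_t^+$ be the same expectation with the terms of the blocks reflected at step $t$ negated. Both have absolute value at most $\Lambda$. Since $\pi(a)$ has mean $a(1-\pi_0(a))$, Lemma~\ref{lem:unbiased} gives
\begin{equation}\label{eq:slopes}
u_t+u_t^+=\frac2\theta\,\E\sum_ix_i^t\ge-O\big(\delta^{-1}m^2\Lambda(w+\Lambda^2)\eps^{1/8}\big)=-o(1).
\end{equation}
The last step holds because $m^2\Lambda(w+\Lambda^2)=O(n^{28c})$, while $\eps^{1/8}\le n^{-1/1600}$.

\emph{The slope at the end of a step.} Condition on $X_{t-1}$ and $\zeta_t$, and let $H(\tau)=h(X_{t-1}+\zeta_t+\tau\one)$. This function is Lipschitz. At each $\tau$, it is touched from below by the smooth function obtained by holding the optimal proof fixed. So wherever $H$ is differentiable, $H'(\tau)=\sum_ig_i(X_{t-1}+\zeta_t+\tau\one)$. Because $\tau_t$ is exponential with mean $s$, integration by parts gives
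\[\E H(\tau_t)=H(0)+s\E H'(\tau_t).\]
Moreover, $\E_{\zeta_t}H(0)\ge h(X_{t-1})-\rho$. This follows from \eqref{eq:taylor}, by using the optimal proof for $X_{t-1}$ and the fact that $\zeta_t$ has mean zero. Hence
\begin{equation}\label{eq:end}
h_t-h_{t-1}\ge su_t-\rho\qquad(1\le t\le m).
\end{equation}

\emph{The slope at the start of a step.} The proof $\phi(X_t')$ is also optimal for $X_t$, and reflecting block $i$ negates $G_i$. Evaluate $M(X_{t+1}')$ on this proof. By \eqref{eq:taylor} and the bound $\E|\tau_{t+1}\one+\zeta_{t+1}|_\infty^2\le4s^2+2\rho/\Lambda^2$,
\begin{equation}\label{eq:start}
h_{t+1}-h_t\ge su_t^+-4\Lambda^2s^2-2\rho\qquad(1\le t<m).
\end{equation}

Add all instances of \eqref{eq:end} and \eqref{eq:start}. The left sides sum to $2(h_m-h_0)-(h_1-h_0)$. By \eqref{eq:end}, $h_1-h_0\ge-s\Lambda-\rho$. Therefore
\[2(h_m-h_0)\ge s\sum_{t=1}^m(u_t+u_t^+)-2s\Lambda-4m\Lambda^2s^2-4m\rho .\]
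The first term is at least $-o(1)$, by \eqref{eq:slopes} and $sm=4$. Our choice of $m$ gives $2s\Lambda\le0.0008$ and $4m\Lambda^2s^2\le0.0064$. Finally, $m\rho=o(1)$ by \eqref{eq:rho}.
\end{proof}

Lemmas~\ref{lem:ends} and \ref{lem:conserved} contradict each other. This proves Theorem~\ref{thm:main}.

\section{Permutation Testing and Zero Knowledge}

We use the following form of the collision lower bound \cite{AS04}, due to Aaronson \cite{Aar12} and stated in \cite[Section 2]{ST19}. For each constant $\alpha\in(0,1)$, every polynomial which approximates $\PTP_{\ell,\alpha}$ to within $1/3$ on its domain has degree $\Omega_\alpha(\ell^{1/3})$. In particular, $\adeg(\PTP_{\ell,\alpha})=\Omega_\alpha(\ell^{1/3})$.

\begin{theorem}\label{thm:ptp}
There is an absolute constant $c'>0$ such that, for every $\alpha\in(0,1)$ and all large enough $N$, every $\QMA(2)$ verifier for $\PTP_{N,\alpha}$ has $\max\{T,w\}>N^{c'}$.
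\end{theorem}
\begin{proof}
Let $n=\lfloor N^{1/(3C+2)}\rfloor$, $\ell=\lfloor N/n\rfloor$ and $F=\PTP_{\ell,\alpha/3}$. Then $\adeg(F)\ge n^C$ for large $N$. Given an instance of $\AND_{n,\alpha/3}\circ F$, define a function on $[N]$ as follows. It acts as the $i$th block on the $i$th interval of length $\ell$, and it fixes the fewer than $n$ remaining points.

A positive instance yields a permutation. A negative instance yields a function whose image has size at most $\frac\alpha3n\ell+\frac\alpha3n\ell+n\le\alpha N$. Each query to this function can be simulated with two queries to the blocks. So Theorem~\ref{thm:main} applies, and any $c'<c/(3C+2)$ suffices.
\end{proof}

As in \cite{Aar12}, zero knowledge below is with respect to the honest verifier.

\begin{theorem}\label{thm:oracle}
There is a classical oracle $A$ with $\SZK^A\not\subseteq\QMA(2)^A$. The separating language has a non-interactive perfect zero-knowledge proof, and it is not in $\QMA(k)^A$ for any polynomially bounded $k$.
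\end{theorem}
\begin{proof}
The oracle encodes an instance $z_j$ of $\PTP_{2^j,1/3}$ for each $j$. The language consists of the strings $1^j$ for which $z_j$ is a permutation.

The zero-knowledge protocol is standard. The common random string is a point $b\in[2^j]$. The prover sends a point $a$, and the verifier checks that $z_j(a)=b$. If $z_j$ is a permutation, then the prover always succeeds, and the transcript is simulated perfectly by choosing $a$ uniformly and setting $b=z_j(a)$. Otherwise the prover succeeds with probability at most $1/3$.

We choose the $z_j$ by diagonalizing against all polynomial-time oracle verifiers with two proofs. For the next verifier, take a large $j$ for which $z_j$ is still undefined. Set to the identity every other undefined instance that the verifier can reach on input $1^j$. The verifier is now a query verifier for $z_j$ with $T,w\le\poly(j)$. By Theorem~\ref{thm:ptp}, it violates completeness or soundness on some instance, and we take that instance as $z_j$. Instances that are never defined are set to the identity.

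Finally, Harrow and Montanaro \cite{HM13} showed that $\QMA(k)=\QMA(2)$ for polynomially bounded $k\ge2$. Their reduction uses the verifier as a black box, so it holds relative to $A$.
\end{proof}

\paragraph{Remarks}
We have made no attempt to optimize the exponent $c'$, and it is far from the $1/4$ known for a single proof \cite{ST19}. Our negative instances contain a small fraction of positive blocks. The argument therefore does not cover the collision problem in which a negative instance must be exactly two-to-one. For general $F$, some positive blocks must be allowed: if $F$ is the OR function, one certificate shows that the blocks are not all negative.

\end{document}
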